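\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theoremin}{Theorem}
\newtheorem{remarkin}{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{clm}{Claim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\e}{\epsilon}

\title{On the fundamental groups of positive Einstein four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Einstein metrics of positive scalar curvature by placing many small Schwarzschild metrics in equilibrium over the round three-sphere. It follows that every finite subgroup of $U(2)$ is the fundamental group of a positive Einstein four-manifold, and that every spherical three-manifold is a collapsed limit of such manifolds.
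\end{abstract}

\section{Introduction}

A closed Riemannian manifold $(M^n,g)$ is called positive Einstein if, after scaling,
\begin{align}
 Ric=g. \label{einstein}
\end{align}
Its fundamental group is finite by Myers' theorem. When $n=3$, the solutions are the space forms $S^3/\Gamma$. Products with spheres show that each of these groups $\Gamma$ also occurs in every dimension $n\ge5$. This argument misses dimension four, since a circle has no Ricci curvature.

The classical four-dimensional examples are covered by $S^4$ or by a del Pezzo surface (\cite{Be}, \cite{Ti}, \cite{CLW}). The order of the fundamental group divides the Euler characteristic of the cover, so it is at most $11$ for these examples. Recently, Ozuch (\cite{Oz}) solved (\ref{einstein}) on infinitely many four-manifolds. His metrics have torus symmetry and collapse to a disk, and he also studies quotients of them. See~\cite{Ke} for new solutions on $S^4$ with Kerr bubbles.

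Does every group which occurs in dimension three also occur in dimension four? We show that it does, together with many other groups.

\begin{theoremin}\label{thm:group}
Every finite subgroup of $U(2)$ is the fundamental group of infinitely many pairwise non-homeomorphic closed positive Einstein four-manifolds.
\end{theoremin}

The fundamental groups of spherical three-manifolds all embed in $U(2)$ (\cite{Sc}). So do the dihedral groups and the groups $\mathbb Z_p\times\mathbb Z_q$. In particular, the binary icosahedral group occurs. As far as we know, no example with non-solvable fundamental group was known before.

One may also ask which spaces are collapsed limits of Einstein four-manifolds. In the Ricci-flat case, Foscolo (\cite{Fo}) obtained the flat orbifolds $T^3/\pm1$, with curvature concentrating at finitely many points. In the positive case, we have the following theorem.

\begin{theoremin}\label{thm:collapse}
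Suppose $Y$ is a closed three-manifold of constant curvature $1$. Then $Y$ is the Gromov-Hausdorff limit of closed four-manifolds $(M_i,g_i)$ with $Ric=g_i$ and $\pi_1(M_i)=\pi_1(Y)$.
\end{theoremin}

Both theorems follow from an equivariant existence theorem.

\begin{theoremin}\label{thm:main}
Suppose $\Gamma\subset SO(4)$ is finite. There is an integer $q$ such that, for every large multiple $N$ of $q$, the manifold $M=\#^{N-1}(S^2\times S^2)$ carries a solution of (\ref{einstein}), an isometric action of $\Gamma\times O(2)$, and an equivariant map $\pi:M\to S^3$ with the following properties.
\begin{itemize}
\item The image of $\pi$ is the complement of $N$ open balls. Their closures are disjoint and are permuted freely by $\Gamma$.
\item Over the complement of the closed balls, $M$ is the product with a circle, and the action is the product action.
\item $\pi$ is a $\delta_N$-Gromov-Hausdorff approximation to the unit sphere, where $\delta_N\to0$.
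\end{itemize}
\end{theoremin}

We start from $S^3\times S^1$ with a short circle, and replace $N$ of the circles by Riemannian Schwarzschild metrics of mass $\frac{\pi}{2N}$. The difficulty is to balance the forces between the Schwarzschild pieces. Their number tends to infinity and they fill the sphere, so symmetry cannot fix their positions, and we have no control of the Hessian of their interaction energy. The proof rests on two estimates. The first one (Theorem~\ref{thm:force}) compares the derivative of a reduced Einstein-Hilbert action with the derivative of a Coulomb type energy. The second one (Theorem~\ref{thm:min}) shows that this comparison alone forces a constrained minimizer of the action to be an interior point.

\begin{remarkin}
Surgery along short circles by the Schwarzschild metric goes back to Anderson (\cite{An}). Metrics of positive Ricci curvature on $\#^{N-1}(S^2\times S^2)$ are due to Sha and Yang (\cite{SY}). Our metrics are static. They can be viewed as Einstein's static universe with the dust replaced by black holes, in the spirit of the lattice universes of Lindquist and Wheeler (\cite{LW}). Static pairs of black holes with positive cosmological constant were found numerically in~\cite{DGSW}.
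\end{remarkin}

\begin{remarkin}
The new points are the general groups and the limit spaces. We claim no novelty for the diffeomorphism types in Theorem~\ref{thm:main}, or for the cyclic groups in Theorem~\ref{thm:group}. We do not know the complete list of groups that occur.
\end{remarkin}

Section 2 sets up the equation and collects facts on the Schwarzschild metric and on potentials. Section 3 contains the estimates. The three theorems are deduced in section 4.

\section{Preliminaries}

Fix a finite group $G\subset SO(4)$ which contains $-1$ and preserves no nonzero Killing field of the unit sphere $(S^3,\gamma_0)$. Let $N$ be a large multiple of $|G|$, and put
\begin{align*}
 m=\frac{\pi}{2N},\quad d=m^{\frac13},\quad \e=d^{\frac1{100}},\quad r_1=\frac m\e,\quad r_2=\frac{\sqrt m}{\e}.
\end{align*}
Then $4\pi mN$ is the volume of $S^3$, and $m\ll r_1\ll r_2\ll d$. We write $A\lesssim B$, or $A=O(B)$, if
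\[
 |A|\le C|\log d|^C B
\]
with $C$ independent of $N$ and of the configuration of points. The logarithms are harmless, since all gains will be powers of $d$.

In coordinates $x\in\R^3$, let $\chi_\rho$ be a standard radial cutoff function, equal to $1$ for $|x|\le\rho$ and to $0$ for $|x|\ge2\rho$. Fix $\alpha\in(0,1)$. Given a length scale $r$, we use the local norms
\[
 |T|_{j,\alpha}=\sum_{i\le j}r^i|\nabla^iT|+r^{j+\alpha}[\nabla^jT]_\alpha,
\]
where the H\"older seminorm is taken at scale $r$.

\subsection{The equation.}

All tensors on four-manifolds will be $O(2)$-invariant. Where the circle acts freely, a metric has the form
\[
 g=e^{-2U}\gamma+e^{2U}d\tau^2,\qquad \tau\in\R/8\pi m\mathbb Z,
\]
with $\gamma$ and $U$ on the three-dimensional base. There we identify a variation $h$ of $g$ with the variation $(k,u)$ of $(\gamma,U)$. Let $d\mu_g=(8\pi m)^{-1}dv_g$.

For a torsion-free connection $D$, let $W=\tr_g(\nabla^g-D)$ be DeTurck's vector field (\cite{De}). Define
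\[
 I(g,D)=\int\Big(R-2-\frac12|W|^2\Big)d\mu_g,\qquad \D X=\tr_g(\Lie_XD).
\]
We say that a tensor $T$ represents the functional $h\mapsto-\int\langle T-\frac12(\tr T)g,h\rangle d\mu_g$. The derivative $\partial_gI$ is represented by the elliptic operator
\[
 \E(g)=Ric-g-\tfrac12\Lie_Wg+W*(\nabla^g-D).
\]
Since $I$ is unchanged when a diffeomorphism acts on both $g$ and $D$, we have
\begin{align}
 \partial_DI[T]=\int\langle W,\tr_gT\rangle d\mu_g,\qquad
 \partial_gI[\Lie_Xg]=-\int\langle W,\D X\rangle d\mu_g. \label{noether}
\end{align}

Suppose $D$ is the Levi-Civita connection of $\gamma_0+d\tau^2$ over some open set. Then $W=e^{2U}W_\gamma$, where $W_\gamma=\tr_\gamma(\nabla^\gamma-\nabla)$ and $\nabla$ is the connection of $\gamma_0$. Put $J=dv_\gamma/dv_{\gamma_0}$. Up to the divergence of a vector field built naturally from $\gamma,U,\gamma_0$, the density of $I$ with respect to $dv_{\gamma_0}$ is
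\begin{align}
 \Lambda=Q_\gamma(\nabla\gamma,\nabla\gamma)+J\left(2\tr_\gamma\gamma_0-2|dU|_\gamma^2-2e^{-2U}\right), \label{lagr}
\end{align}
where $Q_\gamma$ is a quadratic form depending smoothly on $\gamma$. By an algebraic isomorphism, we identify $\E$ there with the pair
\begin{align}
\begin{cases}
 \E_1=Ric(\gamma)-\frac12\Lie_{W_\gamma}\gamma+W_\gamma*\nabla\gamma-2dU^2-2e^{-2U}\gamma,\\
 \E_2=J\left(\Delta_\gamma U+e^{-2U}\right).
\end{cases}\label{reduced}
\end{align}

\subsection{The Schwarzschild metric.}

The Ricci-flat Schwarzschild metric $g_S$ on $\R^2\times S^2$ is given over $\{r=|x|\ge m\}\subset\R^3$ by
\[
 \gamma_S=dr^2+(r^2-m^2)g_{S^2},\qquad e^{2U_S}=\frac{r-m}{r+m}.
\]
The circle action fixes the sphere $r=m$. The functions $x_1,x_2,x_3$ are smooth and harmonic. The next lemma is an infinitesimal form of Israel's uniqueness theorem (\cite{Is}), and we adapt his method.

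\begin{lemma}\label{lma:kernel}
Suppose $m=1$, $(\Delta+2Rm)h=0$ on $g_S$, and $|h|\le Cr^{-\frac12}$. Then $h$ is a linear combination of the tensors $\nabla^2x_a$.
\end{lemma}

\begin{proof}
The one-form $\dv h-\frac12d\tr h$ is harmonic and decays, so it vanishes. Hence $g_S+sh$ satisfies $Ric(\gamma)=2dU^2$ and $\Delta_\gamma U=0$ to first order in $s$. For these equations, Bochner's formula shows that $y=|dU|_\gamma^{1/2}$ satisfies
\[
 \Delta_\gamma y=|dU|^2y+\tfrac12y|A^\circ|^2+y^{-1}|\nabla^Ty|^2,
\]
where $A^\circ$ and $\nabla^T$ are the trace-free second fundamental form and the gradient of the level sets of $U$. The last two terms vanish to second order at $g_S$. Also $\Delta_\gamma\sinh U=|dU|^2\sinh U$. The quotient
\[
 w=\frac{y}{\sinh(-U)}=\frac{2|de^U|_g^{1/2}}{1-e^{2U}}
\]
equals $1$ for $g_S$. Therefore its variation satisfies $\dv_{\gamma_S}(\sinh^2U_S\,\nabla\dot w)=0$. For every smooth invariant metric, $|de^U|_g=\frac14$ on the fixed sphere, so $\dot w=0$ there. At infinity, $|\dot w|\le Cr^{1/2}$. Comparison with the positive solution $r-1$ gives $\dot w=0$.

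On $\{r>1\}$, subtract a Lie derivative so that $\dot U=0$ and $\dot\gamma(\partial_r,\cdot)$ vanishes on the spheres. Then $\dot w=0$ gives $\dot\gamma(\partial_r,\partial_r)=0$. The equation $\Delta_\gamma U=0$ shows that the mean curvature of the spheres does not vary. By the Codazzi equation, $\dot A^\circ$ is divergence-free on $S^2$, hence zero. By the Gauss equation, the curvature of the spheres does not vary. So $\dot\gamma=(r^2-1)\Lie_\eta g_{S^2}$ for a fixed vector field $\eta$ on $S^2$.

We conclude that $h=\Lie_Xg_S$ on $\{r>1\}$, with $\Delta X=0$. Integrate the identity $\nabla^2X=Rm*X+\nabla h*1$ along radial geodesics. It shows that $X$ is bounded near the fixed sphere, so $X$ extends smoothly. It also shows that $\partial X$ tends at the rate $r^{-1/2}$ to a constant matrix, which is skew because $h$ decays. After subtracting a rotation, we have $|X|\le Cr^{1/2}$. Then $\Delta X=0$ implies that $X$ tends to a constant vector. By the maximum principle, $X$ is a combination of the $\nabla x_a$.
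\end{proof}

Fix a nonzero function $\beta\ge0$ in $C_c^\infty((2,3))$, and define
\[
 \ell_a(h)=m^{-2}\int\beta(r/m)\langle h,\nabla^2x_a\rangle_{g_S}d\mu_{g_S}.
\]
These functionals vanish on tensors invariant under $x\mapsto-x$. Let $o_a(g)$ represent $m\ell_a$. It has size $m^{-2}$. For a large constant $\kappa$, put
\[
 D_S=\chi_{\kappa m}\nabla^{g_S}+(1-\chi_{\kappa m})\nabla^{\delta+d\tau^2},
\]
where $\delta$ is the Euclidean metric. Then $W(g_S)=0$, because the $x_a$ are harmonic. Let $L_S$ be the linearization of $\E(g)+g$ at $(g_S,D_S)$, and let $\D_S$ be the corresponding operator $\D$.

\begin{lemma}\label{lma:model}
We can fix $\kappa$ so that the following properties hold.
\begin{itemize}
\item[(a)] Suppose a tensor $s$ and a vector field $Z$ are supported in $\{r\le2r_1\}$, and $|s|_{0,\alpha},|Z|_{0,\alpha}\le mr^{-3}$. Then we can solve
\[
 L_Sh=s+\sum t_ao_a,\quad \ell_a(h)=0,\quad \D_SX=Z
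\]
with $|h|_{2,\alpha}+|X|_{2,\alpha}\lesssim m/r$ and $|t|\lesssim1$.
\item[(b)] There are solutions $Y_a=\partial_a+O(m/r)$ of $\D_SY_a=0$. The matrix $m\ell_a(\Lie_{Y_b}g_S)$ is invertible and independent of $m$.
\item[(c)] For a symmetric matrix $A$ and $a\in\R$, there is a tensor $h_{A,a}$, linear in $(A,a)$, with $L_Sh_{A,a}=0$ and $\ell(h_{A,a})=0$. For $r\ge2m$,
\[
 h_{A,a}=(A,a+\theta_{A,a})+e_{A,a},\qquad \theta_{A,a}=\frac mr\Big(\frac{A(x,x)}{2r^2}-2a\Big),
\]
where $|e_{A,a}|_{2,\alpha}\lesssim(|A|+|a|)m^2r^{-2}$. As distributions on $\R^3$,
\begin{align}
 \Delta\theta_{A,a}=\dv\Big(\big(A-\tfrac12(\tr A)\delta+2a\delta\big)\nabla\big(-\tfrac mr\big)\Big). \label{theta}
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
Scale to $m=1$. On invariant sections, $\Delta+2Rm$ and the vector Laplacian are self-adjoint elliptic systems asymptotic to the Laplacian of $\R^3$. Such systems are Fredholm from $C^{2,\alpha}$ with decay $r^{-1/2}$ to $C^{0,\alpha}$ with decay $r^{-5/2}$, and the range is the annihilator of the kernel (c.f.~\cite{Ba}). The vector Laplacian is invertible by the maximum principle. By Lemma~\ref{lma:kernel}, the problem in (a) is invertible for $-\frac12(\Delta+2Rm)$. Since $D_S-\nabla^{g_S}$ is of order $r^{-2}$ and vanishes for $r\le\kappa$, the operators $\D_S$ and $L_S$ differ from these two operators by at most $C/\kappa$ in norm. So both problems are invertible for large $\kappa$.

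This solves (a) with decay $r^{-1/2}$. The flat Laplacian of each component is then bounded by $Cr^{-3}1_{\{r\le2/\e\}}+Cr^{-7/2}$, and the Newton potential gives the stated decay.

Affine vector fields solve $\D_SX=0$ for $r\ge2\kappa$. So each of them agrees with a global solution up to $O(1/r)$. This defines $Y_a$. As $\kappa\to\infty$, we have $Y_a-\nabla x_a=-\D_S^{-1}\D_S\nabla x_a\to0$, which proves (b).

For (c), let $X$ be the solution asymptotic to $(\frac12A-2a)x$, and put $h_{A,a}=2ag_S+\Lie_Xg_S$. This tensor is invariant under $x\mapsto-x$, and it preserves $Ric=0$ and $W=0$ to first order. Its expansion follows from the formulas for $\gamma_S$ and $U_S$. Since $\theta_{A,a}$ is the derivative of $-m/r$ along $(\frac12A-2a)x$, commuting this vector field with $\Delta$ gives (\ref{theta}).
\end{proof}

\subsection{Configurations and potentials.}

The linearization of (\ref{reduced}), averaged over the Schwarzschild pieces, will be the following operator on $S^3$:
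\[
 \M(k,v)=\Big(-\tfrac12(\Delta+2Rm)k+4v\gamma_0,\ \ \Delta v-4v+\tfrac12\tr k\Big).
\]
On trace-free $k$ it is $-\frac12(\Delta-2)$. On an eigenspace $-\Delta=\mu$, it acts on $(\tr k,v)$ by the matrix
\[
 \begin{pmatrix}\frac12(\mu-4)&12\\ \frac12&-(\mu+4)\end{pmatrix},
\]
whose determinant is $\frac12(4-\mu^2)$. Since $\mu\in\{0,3,8,\dots\}$, the operator $\M$ is invertible.

Let $K(x,y)$ be the kernel of the operator which kills constants and multiplies the other eigenspaces by
\[
 \frac{\mu-4}{\mu^2-4}=\frac{3}{2(\mu+2)}-\frac{1}{2(\mu-2)}.
\]
It is a function of $\dist(x,y)$. The difference $K-(4\pi\dist)^{-1}$ is bounded, and $|\nabla^iK|\le C_i\dist^{-1-i}$.

\begin{definition}
A configuration is a set $p=\{p_1,\dots,p_N\}\subset S^3$ which is a union of free $G$-orbits. It is $c$-separated if $\dist(p_i,p_j)\ge cd$ for $i\ne j$. Define
\[
 \nu=4\pi m\sum_j\delta_{p_j},\quad \Phi=-4\pi m\sum_jK(\cdot,p_j),\quad E(p)=(4\pi m)^2\sum_{i\ne j}K(p_i,p_j).
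\]
Let $\Phi_j$ be the sum $\Phi$ without its $j$-th term. Let $P$ be the solution of $\Delta P=\nu-1$ with mean zero.
\end{definition}

By the matrix above, the second component of $\M^{-1}(0,\nu-1)$ is $\Phi$. Subtracting $\M(0,P)$, we see that
\begin{align}
 \text{the second component of }\ \M^{-1}(-4P\gamma_0,\,4P)\ \text{ is }\ \Phi-P. \label{macro}
\end{align}

Small constants $0<c_1\le c_0$, depending only on $G$, will be chosen in section 3.3.

\begin{definition}
For a $c_1$-separated configuration $p$, put $\rho=\frac14c_1d$ and
\[
 r=\min\{\dist(\cdot,p),d\},\qquad \omega=mr^{-3}\ge1,\qquad F=d+\sup_{r\ge\rho}|\nabla\Phi|.
\]
We call $p$ admissible if $F\le\e^5$. For tensors, define
\[
 \|s\|_*=\sup\omega^{-1}|s|_{0,\alpha},\qquad
 \|h\|=\sup\Big(|h|+\frac{|\nabla h|}{1+mr^{-2}}+\omega^{-1}|\nabla^2h|_{0,\alpha}\Big).
\]
\end{definition}

On the disjoint balls $B_j=B(p_j,2\rho)$ we use normal coordinates $x$. An expression containing a cutoff function is understood on every $B_j$. Put $P_j=P+m/r$ on $B_j$.

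\begin{lemma}\label{lma:pot}
Suppose $p$ is $c_1$-separated, and $f$ is $\Phi$ or $P$. Then
\[
 |f|\lesssim F+\frac mr,\qquad |\nabla f|\lesssim F+\frac m{r^2},\qquad |\nabla^if|\lesssim\frac m{r^{1+i}}\quad(i\ge2),
\]
and $\Delta\Phi=\nu-1+O(F+m/r)$. On $B_j$ we have $|\nabla\Phi_j|+|P_j|+|\nabla P_j|\lesssim F$ and $|\nabla^2\Phi_j|\lesssim1$. Moreover, $|\nabla^iP_j|\lesssim r^{2-i}(1+m/r)$ for $i\ge2$.
\end{lemma}

\begin{proof}
By separation, for every $y\in S^3$,
\begin{align}
 \sum_{\dist(y,p_j)\ge\rho}m\dist(y,p_j)^{-i}\lesssim1+d^{3-i}. \label{sum}
\end{align}
This gives all the bounds on derivatives of order at least two. Integrating them from $r=\rho$ gives the bounds on $\nabla\Phi_j$ and $\nabla\Phi$. The bound on $\Phi$ follows since its mean is zero. On the eigenspaces with $\mu>0$,
\[
 P=\Big(1+\frac1\mu+\frac3{\mu-4}\Big)\Phi,\qquad \Delta\Phi-\nu=\Big(4+\frac2{\mu-2}-\frac6{\mu+2}\Big)P.
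\]
The resolvents here have kernels of order $\dist^{-1}$, with gradients of order $\dist^{-2}$. The remaining bounds follow.
\end{proof}

The kernel of $\Delta+2$ on vector fields of $S^3$ consists of the Killing fields. So this operator is invertible on $G$-invariant fields.

\begin{lemma}\label{lma:green}
Suppose $p$ is $c_1$-separated. Let $\mathcal G$ be the inverse of $\M$, of $\Delta-1$, or of $\Delta+2$ on $G$-invariant vector fields.
\begin{itemize}
\item[(a)] If $\|s\|_*\le1$ and $s=0$ for $r<r'$, where $m\le r'\le d$, then $w=\mathcal Gs$ satisfies
\[
 |w|\lesssim1,\qquad |\nabla w|\lesssim1+\frac m{(r+r')^2},\qquad |\nabla^2w|_{0,\alpha}\lesssim\frac m{(r+r')^3}.
\]
\item[(b)] If $|Z|\le F+mr^{-2}$ and $\|\nabla Z\|_*\le1$, then $w=\mathcal G\dv Z$ satisfies, for $r\ge4m$,
\[
 |w|\lesssim F+\frac mr,\qquad |\nabla w|\lesssim F+\frac m{r^2},\qquad |\nabla^2w|_{0,\alpha}\lesssim\omega.
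\]
\end{itemize}
\end{lemma}

\begin{proof}
The $i$-th derivatives of the Green's kernel are of order $\dist^{-1-i}$. In (a), the integral of $|s|$ over each $B_j$ is $O(m)$, and $s=O(1)$ elsewhere. For the part of $s$ at distance at least $\frac1{10}(r+r')$ from the given point, we differentiate the kernel and use (\ref{sum}). For the remaining part we use the local Schauder estimate.

In (b), move the divergence onto the kernel. The first bound follows by integration. For the second, the part at distance at least $\frac r{10}$ contributes $O(F+mr^{-2})$, and the remaining part contributes $O(|Z|+r|\nabla Z|)$. For the third, apply (a) to $\dv((1-\chi_m)Z)$. The field $\chi_mZ$ has integral $O(m^2)$ on each $B_j$, so it contributes $O(\sum m^2\dist(\cdot,p_j)^{-4})=O(\omega)$.
\end{proof}

\section{Some estimates for the reduced action}

Let $p$ be admissible. In $S^3\times S^1$, replace each $B_j\times S^1$ by the region $\{r<2\rho\}$ of the Schwarzschild manifold. This gives a closed manifold $M_p$ with an action of $G\times O(2)$ and a projection $\pi:M_p\to S^3$. All tensors will be invariant under this action. Put
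\[
 D_p=\chi_{\kappa m}\nabla^{g_S}+(1-\chi_{\kappa m})\nabla^{\gamma_0+d\tau^2},\qquad I_p=I(\cdot,D_p).
\]
Let $\ell$ denote the collection of the functionals $\ell_a$ of all the Schwarzschild pieces. Let $t\cdot o$ denote a combination of the corresponding tensors $o_a$, and $|t|$ its largest coefficient. The connection $D_p$ and the slice $\{\ell(g)=0\}$ do not depend on the choice of normal coordinates.

\subsection{Solve the equation modulo translations.}

Put
\[
 a_j=P_j(p_j),\qquad b=P+\chi_\rho\frac mr,\qquad U_1=\chi_\rho\theta_{0,a_j}=-2a_j\chi_\rho\frac mr.
\]
Then $|b|+|\nabla b|\lesssim F$ and $b(p_j)=a_j$. Let $g'$ be the metric given by
\[
 (\gamma,U)=(\gamma_0,P+U_1)+\chi_\rho\Big(\gamma_S-\delta,\,U_S+\frac mr\Big)+\chi_{r_1}e_{0,a_j}.
\]
Our approximate solution is
\[
 \tilde g=\chi_{5m}(g_S+h_{0,a_j})+(1-\chi_{5m})g'.
\]
It satisfies $\ell(\tilde g)=0$. Norms on $M_p$ are taken with respect to $\tilde g$. By Lemma~\ref{lma:pot}, its curvature is $O(\omega)$, and for $r\ge2m$ the norms of $h$ and of $(k,u)$ agree up to logarithmic factors.

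\begin{lemma}\label{lma:error}
Let $s^0=(1-\chi_{r_1})(-4b\gamma_0,\ 2b-\Delta U_1)$. Then
\[
 \|s^0\|_*\lesssim F,\qquad \|\E(\tilde g)+s^0\|_*\lesssim\e F.
\]
\end{lemma}

\begin{proof}
The first bound is clear. For $r\le r_1$ we have
\[
 |\tilde g-g_S-h_{0,a_j}|_{2,\alpha}\lesssim F^2+Fr+r^2,\qquad |D_p-D_S|_{1,\alpha}\lesssim r.
\]
Since $L_Sh_{0,a_j}=0$, it follows that $|\E(\tilde g)|_{0,\alpha}\lesssim(F^2+Fr+r^2)r^{-2}\lesssim\e F\omega$.

For $r\ge r_1$ we use (\ref{reduced}). The pure Schwarzschild terms cancel, $Ric(\gamma_0)=2\gamma_0$, and $\Delta P=-1$. Also $e^{-2U}=1-2b+O(F^2+m/r)$. Therefore
\[
 \E(\tilde g)=(4b\gamma_0,\ \Delta U_1-2b)+O\Big(F^2+\frac mr+\frac{Fm}{r^2}+\frac{Fm^2}{r^4}\Big).
\]
The error is $O(\e F\omega)$, because $r_1\le r\le d\le F\le\e^5$. So is the main term for $r\le2r_1$.
\end{proof}

Let $L$ be the linearization of $\E$ at $\tilde g$. In the next proof, the Schwarzschild pieces together produce a term of order zero in $\M$, as in homogenization of perforated domains (\cite{CM}).

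\begin{lemma}\label{lma:linear}
For every $s$, the problem $Lh=s+t\cdot o(\tilde g)$, $\ell(h)=0$ has a unique solution. It satisfies $\|h\|+|t|\lesssim\|s\|_*$.
\end{lemma}

\begin{proof}
For $r\le4r_1$, we have $|(L-L_S)h|_{0,\alpha}\lesssim Fr^{-2}|h|_{2,\alpha}\lesssim\e\omega|h|_{2,\alpha}$. For $r\ge r_1$, put $\hat k=k-\frac12(\tr k)\gamma_0$. Since $(F+mr^{-2})(1+mr^{-2})\lesssim\e\omega$ there, (\ref{reduced}) gives
\begin{align}
 Lh=\M(k,u)+\big(0,\ 2u-\dv(\hat k\nabla P)\big)+O(\e\omega\|h\|). \label{outer}
\end{align}
Let $\|s\|_*\le1$. We first solve the problem up to an error $O(\e)$.

\emph{Step 1. The source vanishes for $r<r_1$.} Let $(k,v)=\M^{-1}s$, and define $u_1$ by
\[
 (\Delta-1)u_1=\dv Z,\qquad Z=(\hat k+2v\gamma_0)\nabla P.
\]
Lemma~\ref{lma:green}(a) applies to $(k,v)$ with $r'=r_1$, and Lemma~\ref{lma:green}(b) applies to $u_1$. Near $p_j$, put $(A,a)=(k,v)(p_j)$ and
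\[
 w=(k-A,\ v-a+u_1-\theta_{A,a}).
\]
We claim that
\begin{align}
 |w|_{2,\alpha}\lesssim\e,\qquad |\Delta_\delta w|_{0,\alpha}\lesssim\e\omega\qquad\text{for }5m\le r\le2r_1. \label{w}
\end{align}
Indeed, on $B(p_j,4r_1)$ the gradient of $(k,v)$ is $O(\e/r_1)$. So $Z$ differs there from the vector field in (\ref{theta}) by $O(F+\e^2/r)$, with the corresponding bounds on derivatives. This gives the second estimate. In the Green's formula for $u_1-\theta_{A,a}$, this difference contributes $O(\e^2)$, and the exterior of the ball contributes $O(F+m/r_1)=O(\e)$. Interior estimates complete the proof of (\ref{w}).

Define $h=(k,v+u_1)$ for $r\ge2r_1$, and
\[
 h=h_{A,a}-(1-\chi_{r_1})e_{A,a}+(1-\chi_{5m})w\qquad\text{for }r\le2r_1.
\]
Then $\ell(h)=0$ and $\|h\|\lesssim1$. For $r\le r_1$, the operator $L_S$ differs from a constant multiple of the flat Laplacian, on each of the two components, by terms of relative size $m/r$. So $Lh=O(\e\omega)$ by (\ref{w}). For $r\ge r_1$, the term $\chi_{r_1}e_{A,a}$ contributes $O(\e\omega)$, and (\ref{outer}) gives
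\[
 Lh=s+\big(0,\ 2v+\dv(2v\nabla P)\big)+O(\e\omega).
\]
Since $\Delta P=-1$ there, the middle term is $2\langle\nabla v,\nabla P\rangle=O(\e\omega)$. Hence $\|Lh-s\|_*\lesssim\e$.

\emph{Step 2. The general case.} Apply Lemma~\ref{lma:model}(a) to $\chi_{r_1}s$ near each $p_j$, and multiply the solutions by $\chi_{2r_1}$. Up to an error $O(\e)$, the remaining source vanishes for $r<r_1$ and has norm $O(1)$. So Step 1 applies to it.

Iteration removes the errors and gives a solution with the stated bound. The map $(h,t)\mapsto(Lh-t\cdot o,\ell(h))$ has index zero, and we have shown that it is onto. Uniqueness follows.
\end{proof}

\begin{theorem}\label{thm:solve}
For every admissible $p$, the restriction of $I_p$ to $\{\ell(g)=0\}$ has a unique critical point $g_p$ with $\|g_p-\tilde g\|\le\e$. It is nondegenerate, and $\|g_p-\tilde g\|\lesssim F$. For $r_2\le r\le2r_2$ it satisfies
\begin{align}
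 |\gamma-\gamma_0|+|\nabla\gamma|\lesssim F,\qquad |\nabla(U-\Phi)|\lesssim\e F. \label{annulus}
\end{align}
\end{theorem}

\begin{proof}
We must solve $\E(\tilde g+h)=t\cdot o(\tilde g+h)$ with $\ell(h)=0$. The nonlinear terms have the forms
\[
 h*\nabla^2h,\quad \nabla h*\nabla h,\quad O(1+mr^{-2})*h*\nabla h,\quad O(\omega)*h*h,\quad O(\omega)\,t*h,
\]
with coefficients smooth in $h$. Since $(1+mr^{-2})^2\le4\omega$, they have Lipschitz constant $O(\sigma)$ on the ball $\|h\|+|t|\le\sigma$. Lemma~\ref{lma:error}, Lemma~\ref{lma:linear} and the contraction principle give existence, uniqueness, nondegeneracy, and the bound on $h$. The first part of (\ref{annulus}) follows.

The same lemmas show that $h$ differs by $O(\e F)$ in norm from the tensor which Step 1 associates with $s^0$. Let $(k,v)=\M^{-1}s^0$. On the annulus we have $mr^{-2}\le\e^2$, so the gradients of $u_1$, $U_1$ and $U_S+m/r$ are $O(\e F)$. Hence
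\[
 \nabla U=\nabla P+\nabla v+O(\e F).
\]
It remains to identify $v$. The singular part of the distribution $\Delta U_1$ is
\[
 2b\nu=2b+\dv(2b\nabla P)-2\langle\nabla b,\nabla P\rangle.
\]
Therefore, as distributions on $S^3$,
\begin{align*}
 s^0={}&(-4P\gamma_0,\,4P)+\big(0,\ \dv(2b\nabla P-\nabla U_1)\big)\\
 &+O\Big(F^2+\frac mr+\frac{Fm}{r^2}+F1_{\{r\le2r_1\}}\Big).
\end{align*}
By (\ref{macro}), the first term contributes $\Phi-P$ to $v$. By Lemma~\ref{lma:green}(b), the second contributes $O(F(F+\e^2))$ to $\nabla v$ on the annulus. Integrating the third against $\dist^{-2}$ gives $O(F^2+Fd)$. This proves (\ref{annulus}).
\end{proof}

\subsection{Estimate the derivative of the action by the derivative of the energy.}

Define the reduced action by $S(p)=I_p(g_p)$. By nondegeneracy and uniqueness, it is smooth near every admissible configuration.

A variation of $p$ is an equivariant family $v=(v_j)$ of tangent vectors. Let $\xi_j$ be the Killing field of $S^3$ with $\xi_j(p_j)=v_j$ and $\nabla\xi_j(p_j)=0$. Since $g_p$ is critical in its slice, we may compute $dS(v)$ along any family of metrics through $g_p$ which stays in the moving slices. We shall use two such families.

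\begin{theorem}\label{thm:force}
For every admissible $p$, we have $|dS(v)-2dE(v)|\lesssim\e Fm\sum_j|v_j|$.
\end{theorem}

\begin{proof}
Put $\chi=\chi_{r_2}$ and $\phi=(\gamma,U)$. Transport $g_p$ on $\{r\le r_2\}$ by the isometries generated by $\xi_j$. Keep it fixed on $\{r\ge2r_2\}$, and interpolate so that $\dot\phi=-\chi\Lie_{\xi_j}\phi$. This family stays in the slices. The density (\ref{lagr}) is natural under isometries of $\gamma_0$, so its variation is
\[
 -\chi\,\xi_j(\Lambda)-\frac{\partial\Lambda}{\partial\nabla\phi}(d\chi\otimes\Lie_{\xi_j}\phi).
\]
A region which moves rigidly does not change its contribution to $I$. Integration by parts then shows that $p_j$ contributes
\begin{align}
 \int_{r_2\le r\le2r_2}\Big(\xi_j(\chi)\Lambda-\frac{\partial\Lambda}{\partial\nabla\phi}(d\chi\otimes\Lie_{\xi_j}\phi)\Big)dv_{\gamma_0} \label{flux}
\end{align}
to $dS(v)$. Assume $|v_j|=1$.

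By (\ref{annulus}), the term $Q_\gamma$ contributes $O(r_2^2F^2)$. Since $\int\xi_j(\chi)=0$, the terms of $\Lambda$ without derivatives contribute only through their oscillation, which gives $O(r_2^3F+mr_2)$. In the term $-2J|dU|_\gamma^2$, replacing $\gamma$ by $\gamma_0$ costs $O(Fr_2^2\e^4)$, and replacing $U$ by $\Phi$ costs $O(\e Fr_2^2\e^2)$. All these errors are $O(\e Fm)$. So, up to this error, (\ref{flux}) equals
\[
 \int\Big(4\langle\nabla\Phi,\nabla\chi\rangle\xi_j(\Phi)-2|\nabla\Phi|^2\xi_j(\chi)\Big)dv_{\gamma_0}.
\]
Write $\Phi=-4\pi mK(\cdot,p_j)+\Phi_j$. The part quadratic in $K$ vanishes by symmetry, and the part quadratic in $\Phi_j$ is $O(r_2^2F^2)$. In the mixed part, up to $O(mr_2)$, we may use the Euclidean metric, the function $-m/r$, and the constant vector $\nabla\Phi_j(p_j)$. The tensor $4d\Phi^2-2|d\Phi|^2\delta$ has divergence $4\Delta\Phi\,d\Phi$, and $\Delta(-m/r)=4\pi m\delta_0$. Hence the mixed part is $-16\pi m\,d\Phi_j(v_j)$. This finishes the proof, since $dE(v)=-8\pi m\sum d\Phi_j(v_j)$.
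\end{proof}

\begin{theorem}\label{thm:critical}
Suppose $p$ is admissible and $dS=0$ at $p$. Then $g_p$ satisfies (\ref{einstein}).
\end{theorem}

\begin{proof}
Write $g=g_p$. On $\{r\ge2\kappa m\}$, put $V_v=\chi_{r_2}\xi_j$. Since Killing fields preserve the connection, $\D V_v$ is supported in the annuli $r_2\le r\le2r_2$. Let $Z_v$ be its extension by zero to $M_p$. Identify the nearby manifolds with $M_p$ by the flow of $V_v$, moving the Schwarzschild pieces rigidly. The slices then coincide, and only the connection changes, on these annuli. By (\ref{noether}),
\begin{align}
 dS(v)=\int\langle W,Z_v\rangle d\mu_g. \label{dS}
\end{align}

\begin{clm}
The map $\mathcal A(X,v)=\big(\D X-Z_v,\ m\ell(\Lie_Xg)\big)$ is onto.
\end{clm}

Suppose $\|Z\|_*+|c|\le1$. It suffices to reach $(Z,c)$ up to an error $O(\e)$, and to iterate. By Lemma~\ref{lma:model}(a) and (b), near each $p_j$ there is a field $X_j=v_j+O(m/r)$, with $|v_j|\lesssim1$, such that
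\[
 \D_SX_j=\chi_{r_1}Z,\qquad m\ell(\Lie_{X_j}g_S)=c_j.
\]
Let $X=\chi_{2r_1}X_j+(1-\chi_{2r_1})V_v$. Since $|g-g_S|_{2,\alpha}\lesssim F$ for $r\le4r_1$, we obtain
\[
 \mathcal A(X,v)=(Z-Z',c)+O(\e),
\]
where $\|Z'\|_*\lesssim1$ and $Z'=0$ for $r<r_1$.

Next let $X'=(\Delta+2)^{-1}Z'$ on $S^3$, let $v_j'=X'(p_j)$, and consider the pair
\[
 \big((1-\chi_{2\kappa m})(X'-V_{v'}),\ -v'\big).
\]
By Lemma~\ref{lma:green}(a), its vector field has $C^{2,\alpha}$ norm $O(\e^2)$ for $r\le4\kappa m$. For $r\ge4\kappa m$, the first component of its image is
\[
 \D X'=Z'+O\Big(\Big(F+\frac mr\Big)\frac m{(r+r_1)^3}\Big)=Z'+O(\e\omega).
\]
So its image is $(Z',0)+O(\e)$, and the Claim is proved.

Now solve $\mathcal A(X,v)=(W,0)$. The functional $\partial_gI$ is a combination of the $\ell$'s, so it vanishes on $\Lie_Xg$. By (\ref{noether}) and (\ref{dS}),
\[
 \int|W|^2d\mu_g=-\partial_gI[\Lie_Xg]-dS(v)=0.
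\]
Thus $W=0$, and (\ref{noether}) shows that $\partial_gI$ vanishes on all Lie derivatives. Testing with cutoffs of the fields $Y_a$ and using Lemma~\ref{lma:model}(b), we obtain $t=0$. Hence $Ric-g=\E(g)=0$. The metric is smooth by elliptic regularity.
\end{proof}

\subsection{Estimate a minimizing configuration.}

Let $\Omega$ be the compact set of $c_0$-separated configurations with $E\le d^{1/2}$. The separation argument below is a variant of an argument of Lieb for Coulomb gases (c.f.~\cite{PS}).

\begin{theorem}\label{thm:min}
We can choose $c_0$ and $c_1$ so that the following holds for large $N$. The set $\Omega$ is nonempty and consists of admissible configurations, and every minimizer of $S$ on $\Omega$ is an interior point of $\Omega$.
\end{theorem}

\begin{proof}
The points of $S^3$ with nontrivial stabilizer in $G$ form a finite union $\Sigma$ of great circles.

\emph{Step 1. $\Omega$ is nonempty and admissible.} We use a theorem of Gigante and Leopardi (\cite{GL}). For large $n$, a connected Ahlfors $3$-regular space of finite measure has a partition into $n$ sets of equal measure, each of diameter at most $Cn^{-1/3}$ and containing a ball of radius $C^{-1}n^{-1/3}$. Apply this to $S^3/G$ with $n=N/|G|$. In the inner half of each ball, choose a point whose distance from $\Sigma$ is at least a fixed multiple of $d$. For small $c_0$, the resulting configuration is $c_0$-separated. Comparing $\Phi_j(p_j)$ with $\int K(p_j,\cdot)=0$ and using (\ref{sum}), we find $E\lesssim d$.

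Now let $p\in\Omega$, and put $\bar\nu=e^{d^2\Delta}\nu$, $\bar\Phi=e^{d^2\Delta}\Phi$. The smoothed kernel $e^{2d^2\Delta}K$ is $O(1/d)$, and it differs from $K$ by $O(d\dist^{-2})$. Since $-1\in G$, the eigenvalue $\mu=3$ does not occur in $\nu$. For $\mu\ge8$ we have $0<\frac{\mu(\mu-4)}{\mu^2-4}\le1$. Hence
\[
 \int|\nabla\bar\Phi|^2\le\iint K\,d\bar\nu\,d\bar\nu\le E+O(d)\lesssim d^{\frac12}.
\]
By (\ref{sum}), we also have
\begin{align}
 |\nabla^2\bar\Phi|\lesssim1,\qquad \sup|\nabla\bar\Phi|=F+O(d). \label{smooth}
\end{align}
It follows that $F^5\lesssim d^{1/2}$, that is, $F\lesssim\e^{10}$.

\emph{Step 2. Moving one orbit.} Let $p$ minimize $S$ on $\Omega$. For each $i$, define
\[
 \Psi_i(y)=-4\pi m\sum_{z\in p\setminus Gp_i}K(y,z)-2\pi m\sum_{\sigma\in G\setminus\{1\}}K(y,\sigma y).
\]
Replacing the orbit $Gp_i$ by $Gy$ changes $E$ by $-8\pi m|G|(\Psi_i(y)-\Psi_i(p_i))$. Call $y$ allowed if the new configuration is $c_0$-separated.

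If $c_1$ is small in terms of $c_0$, then $p_i$ can be joined to any allowed $y$ by a path of length at most $C(\dist(y,p_i)+d)$ along which the configuration stays $c_1$-separated. To see this, take a chain of points with steps at most $3d$, whose distances from $\Sigma$ and from $p\setminus Gp_i$ are at least a fixed multiple of $d$. Near each step there are only boundedly many points and arcs to avoid. So a broken geodesic through a suitable intermediate point avoids small neighborhoods of them.

Along this path, $F$ stays $O(F(p))$ by Lemma~\ref{lma:pot}, so Theorem~\ref{thm:force} applies. Put $\eta=\e^{1/2}F$. For every allowed $y$, we have
\begin{align}
 \Psi_i(y)-\Psi_i(p_i)\le\eta\,(\dist(y,p_i)+d). \label{move}
\end{align}
Otherwise the move decreases $E$, so it ends in $\Omega$, and by Theorem~\ref{thm:force} it also decreases $S$.

\emph{Step 3. Removing the restriction on $y$.} Suppose $y$ is within distance $c_0d$ of a point of $p\setminus Gp_i$, or of some $\sigma y$ with $\sigma\ne1$. We claim that
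\begin{align}
 \frac1{|B(y,d)|}\int_{B(y,d)}\Psi_i\ \ge\ \Psi_i(y)+\Big(\frac1{2c_0}-C_G\Big)d^2, \label{lieb}
\end{align}
where $C_G$ depends only on $G$, once $N$ is large.

The mean of a function over $B(y,d)$, minus its value at $y$, is the integral of its Laplacian against a nonnegative kernel. This kernel is supported in the ball, where it equals $(4\pi\dist)^{-1}$ up to $C/d$. Apply this to the first sum in $\Psi_i$, using the formula for $\Delta\Phi$ in Lemma~\ref{lma:pot}. All point masses contribute nonnegatively, and one within distance $c_0d$ contributes at least $(c_0^{-1}-C)d^2$. The other terms contribute at least $-Cd^2-o(d^2)$. In the second sum, each term has mean at least $-C_Gd^2$, since $\dist(\cdot,\Sigma)^{-1}$ is locally integrable. Its value at $y$ is at most $-\frac m{2\dist(y,\sigma y)}+Cm$. This proves (\ref{lieb}).

The function $\psi=\eta\big(\dist(\cdot,p_i)^2+(\eta+d)^2\big)^{1/2}$ satisfies $\Delta\psi\le3$ as a distribution. So its mean over $B(y,d)$ is at most $\psi(y)+d^2$. Fix $c_0$ so small that $\frac1{2c_0}-C_G\ge2$. By (\ref{lieb}), a maximum point of $\Psi_i-\psi$ on $S^3$ is allowed. Applying (\ref{move}) at this point, we obtain
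\begin{align}
 \Psi_i(y)-\Psi_i(p_i)\le\eta\,(\dist(y,p_i)+\eta+2d)\qquad\text{for all }y\in S^3. \label{all}
\end{align}

\emph{Step 4. We have $F\le\e^{-1/4}d$.} By Lemma~\ref{lma:pot}, $\Psi_i(p_i)=\bar\Phi(p_i)+O(Fd)$. Every $y$ is within distance $d$ of a point $y'$ whose distances from $p$ and $\Sigma$ are at least a fixed multiple of $d$. There $\Psi_i(y')=\bar\Phi(y)+O(Fd)$. So (\ref{all}) gives
\begin{align}
 \bar\Phi(y)-\bar\Phi(p_i)\le\eta\,(\dist(y,p_i)+\eta)+O(Fd)\qquad\text{for all }y\text{ and }i. \label{bar}
\end{align}

Suppose $F>\e^{-1/4}d$. Let $x$ be a maximum point of $|\nabla\bar\Phi|$, and let $z$ be a minimum point of $\bar\Phi+\frac1{12}\dist(x,\cdot)^2$. Laplacian comparison gives $\Delta\bar\Phi(z)\ge-\frac12$. Since $\Delta\bar\Phi=\bar\nu-1+O(F)$, we have $\bar\nu(z)\ge\frac14$. By separation and the decay of the heat kernel, $z$ is within distance $O(d)$ of some $p_i$. Then (\ref{bar}) yields
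\[
 \tfrac1{12}\dist(x,z)^2\le\bar\Phi(x)-\bar\Phi(z)\le\eta\,(\dist(x,z)+\eta)+O(Fd).
\]
Hence $\dist(x,p_i)\lesssim\eta+\sqrt{Fd}\lesssim\e^{1/8}F$, and $|\bar\Phi(x)-\bar\Phi(p_i)|\lesssim\e^{1/8}F^2$. On the other hand, move from $x$ in the direction of the gradient. By (\ref{smooth}), we reach a point $y$ with $\dist(x,y)\le F$ and $F^2\lesssim\bar\Phi(y)-\bar\Phi(x)$. Now (\ref{bar}) gives $F^2\lesssim\e^{1/8}F^2$, which is impossible for large $N$.

\emph{Step 5. Conclusion.} By Step 4,
\[
 E(p)=-4\pi m\sum_j\Phi_j(p_j)=O(F)<d^{\frac12}.
\]
Also $\eta\le\e^{1/4}d$. Suppose some $p_i$ is at distance exactly $c_0d$ from another point of $p$. Then (\ref{lieb}) gives $y\in B(p_i,d)$ with $\Psi_i(y)\ge\Psi_i(p_i)+2d^2$, which contradicts (\ref{all}). So all the inequalities defining $\Omega$ are strict at $p$.
\end{proof}

\section{Applications of the estimates}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
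Lift $\Gamma$ to $SU(2)\times SU(2)$. Each of its two projections lies in a finite non-abelian subgroup of $SU(2)$, since a cyclic subgroup lies in a binary dihedral one. Let $G\subset SO(4)$ be the image of the product of these two subgroups. Then $G$ contains $\Gamma$ and $-1$, and it fixes no nonzero element of $\mathfrak{su}(2)\oplus\mathfrak{su}(2)$. Put $q=|G|$.

By Theorem~\ref{thm:min}, the function $S$ has an admissible critical point $p$. By Theorem~\ref{thm:critical}, the metric $g_p$ solves (\ref{einstein}). The first two properties hold by construction, with the balls $B(p_j,m)$. The manifold $M_p$ is the boundary of
\[
 \Big(S^3\setminus\bigcup_jB(p_j,m)\Big)\times D^2,
\]
which is a boundary connected sum of $N-1$ copies of $S^2\times D^3$. Hence $M_p=\#^{N-1}(S^2\times S^2)$.

For $r\ge r_1$, the metric $g_p$ agrees with $\gamma_0+d\tau^2$ up to a relative error $O(\e)$, and the circles have length $O(m)$. The remaining pieces have diameter $O(r_1)$, and they are at least $\frac12c_0d$ apart. Since $r_1/d$ is a positive power of $d$, the map $\pi$ changes distances by $o(1)$. Its image is $m$-dense.
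\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Apply Theorem~\ref{thm:main} to $\Gamma\subset U(2)\subset SO(4)$. Let $\sigma\in\Gamma$ act on $M$ as the element $(\sigma,\det\sigma)$ of $\Gamma\times SO(2)$, where $\det$ is the complex determinant.

Suppose $\sigma\ne1$ fixes a point $z\in M$. Then $\sigma$ fixes $\pi(z)$, so its eigenvalues are $1$ and $\det\sigma$. Hence $\det\sigma\ne1$. Since the closed balls are permuted freely, $\pi(z)$ lies outside them. So $\sigma$ acts on the circle through $z$ by a nontrivial rotation, which is a contradiction.

Therefore the action is free. Since $M$ is simply connected, $M/\Gamma$ is a positive Einstein manifold with fundamental group $\Gamma$. Its Euler characteristic $2N/|\Gamma|$ takes infinitely many values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
Write $Y=S^3/\Gamma$, where $\Gamma\subset SO(4)$ acts freely, and apply Theorem~\ref{thm:main}. Since $\pi$ is equivariant, $\Gamma\times\{1\}$ acts freely on $M$. The map $\pi$ descends to a $\delta_N$-approximation from $M/\Gamma$ to $Y$.
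\end{proof}

\end{document}
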